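\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Mp}{\mathcal M^+}
\newcommand{\Mm}{\mathcal M^-}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\mathcal S}
\newcommand{\Reg}{\mathcal R}
\newcommand{\bd}{\partial\Omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\ }

\title{The boundary trace of positive solutions\\ of fully nonlinear equations with absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

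\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a uniformly elliptic, positively homogeneous operator, not assumed to be convex or concave. We prove that, for every $q>1$, every positive solution of $F(x,D^2u)=u^q$ in a bounded Lipschitz domain is $\sigma$-moderate and is determined by its boundary trace. We also characterize the removable compact subsets of the boundary by a capacity, and the singular points of maximal solutions by a Wiener test. The proofs rest on the comparison principle and Harnack's inequality.

\medskip\noindent\textbf{R\'esum\'e.}
Soit $F$ un op\'erateur uniform\'ement elliptique et positivement homog\`ene. Nous montrons que toute solution positive de $F(x,D^2u)=u^q$, $q>1$, dans un domaine lipschitzien born\'e est $\sigma$-mod\'er\'ee et d\'etermin\'ee par sa trace au bord.
\end{abstract}

\section*{Version fran\c caise abr\'eg\'ee}

\`A une fonction positive $u$ sur $\Omega$ on associe l'int\'egrale $W_u(y)$ de $u^{q-1}\rho^{2-N}$ sur un c\^one de sommet $y\in\bd$, o\`u $\rho$ est la distance au bord. Les solutions de \eqref{eq} pour lesquelles $W_u$ est born\'ee sont comparables \`a des solutions de $F(x,D^2h)=0$ (Th\'eor\`eme~\ref{tame}). Toute solution positive est limite croissante de telles solutions (Th\'eor\`eme~\ref{main}). Elle est d\'etermin\'ee par l'ensemble $\{W_u=\infty\}$ et par son comportement non tangentiel aux autres points du bord (Th\'eor\`eme~\ref{unique}). Enfin, une capacit\'e d\'efinie \`a partir de $W$ caract\'erise les compacts \'eliminables et fournit un crit\`ere de Wiener (Th\'eor\`eme~\ref{cap}).

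\section{Introduction and statement of results}

We study the positive solutions of
\begin{equation}\label{eq}
-F(x,D^2u)+u^q=0,\qquad q>1,
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\R^N$, $N\ge2$. The function $F(x,X)$ is defined for $x\in\Omega$ and symmetric matrices $X$, and satisfies:
\begin{itemize}
\item[(F1)] $\Mm(X-Y)\le F(x,X)-F(x,Y)\le\Mp(X-Y)$, where $\mathcal M^\pm$ are the Pucci operators with constants $0<\lambda\le\Lambda$;
\item[(F2)] $F(x,tX)=tF(x,X)$ for $t\ge0$;
\item[(F3)] $|F(x,X)-F(x',X)|\le C_G|x-x'|\,\|X\|$ for $x,x'$ in any compact set $G\subset\Omega$.
\end{itemize}
No estimate below depends on $C_G$. This class contains the linear operators $a_{ij}(x)\partial_{ij}$ with locally Lipschitz coefficients, the Pucci operators, and the Bellman and Isaacs operators built from them. Solutions, subsolutions and supersolutions are continuous, non-negative, and understood in the viscosity sense. A solution of $F(x,D^2h)=0$ is called \emph{$F$-harmonic}. As in \cite{DK}, a solution of \eqref{eq} is \emph{moderate} if it has an $F$-harmonic majorant, and \emph{$\sigma$-moderate} if it is an increasing limit of moderate solutions.

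For $F=\Delta$ and smooth $\Omega$, the positive solutions were classified in several stages. The subcritical range $q<(N+1)/(N-1)$ was treated by Le Gall \cite{LG} when $q=N=2$, and by Marcus and V\'eron \cite{MV1} in general. For larger $q$ the classical trace does not determine the solution. Dynkin and Kuznetsov \cite{DK} introduced the fine trace for $q\le2$, and Marcus and V\'eron \cite{MV3} the precise trace for all $q$. These traces determine the $\sigma$-moderate solutions, so the problem became whether every solution is $\sigma$-moderate. This was proved by Mselati \cite{Ms} for $q=2$, by Dynkin \cite{Dy} for $q\le2$ using the capacitary estimates of \cite{MV2}, and by Marcus \cite{Ma} for all $q$. Lipschitz domains are studied in \cite{MV4,AM}.

These works depend on the linearity of the operator, through Green and Poisson kernels, duality, or superprocesses. None of these is available for \eqref{eq}. Positive $F$-harmonic functions have no integral representation, and for non-convex $F$ the sum of two supersolutions need not be a supersolution. The results we know for nonlinear $F$ concern removable or isolated singularities \cite{La,FQ}, large solutions \cite{AQ}, and singular $F$-harmonic functions in cones \cite{ASS}. Here we prove $\sigma$-moderateness and uniqueness for all positive solutions, with no restriction on their singular set.

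\medskip\noindent\emph{Notation.}
(a) $\rho(x)=\dist(x,\bd)$, and $x_0\in\Omega$ is a fixed point. The letters $c,C$ denote positive constants depending only on $N,q,\lambda,\Lambda,\rho(x_0)$ and on the diameter and Lipschitz character of $\Omega$. We write $f\approx g$ for $cg\le f\le Cg$.

\noindent(b) For $x\in\bar\Omega$ and $\alpha>1$ put $\Gamma_\alpha(x)=\{\xi\in\Omega:|\xi-x|<\alpha\rho(\xi)\}$. A \emph{nontangential} limit at $y\in\bd$ is a limit taken in every $\Gamma_\alpha(y)$. We fix a large aperture $A$, depending only on $\Omega$ and specified in Section~2, and write $\Gamma=\Gamma_A$.

\noindent(c) For a continuous $u\ge0$ in $\Omega$ put
\[
W_u(x)=\int_{\Gamma(x)}u^{q-1}\rho^{2-N}\,d\xi\quad(x\in\bar\Omega),\qquad W^*_u=\sup_{\bd}W_u .
\]
We call $u$ \emph{tame} if $W_u^*<\infty$.

\medskip
Up to bounded factors, tame solutions and tame $F$-harmonic functions are the same objects.

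\begin{theorem}\label{tame}
\textup{(i)} If $v$ is a solution of \eqref{eq} and $W_v^*\le M$, there is an $F$-harmonic function $h$ with $v\le h\le C(M)v$. In particular $v$ is moderate.

\textup{(ii)} If $h>0$ is $F$-harmonic and $W_h^*\le M$, there is a solution $v$ of \eqref{eq} with $c(1+M)^{-1/(q-1)}h\le v\le h$.
\end{theorem}

The next theorem is our main result. Note that $W_u$ is finite in $\Omega$, by the Keller--Osserman estimate.

\begin{theorem}\label{main}
Every positive solution $u$ of \eqref{eq} is $\sigma$-moderate. More precisely, there is an increasing sequence of tame solutions $v_k$ such that
\[
\Big(1-\frac{C(1+W_u)}{k}\Big)u\le v_k\le u\quad\text{in }\Omega .
\]
\end{theorem}

It yields a dichotomy at each boundary point.

\begin{corollary}\label{dich}
Let $u$ be a positive solution and $y\in\bd$. Then
\begin{quote}
\textbf{either} $W_u(y)=\infty$, and $u/h$ is unbounded in $\Gamma(y)$ for every tame $F$-harmonic $h>0$,

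\textbf{or} $W_u(y)<\infty$, and there is a tame $F$-harmonic $h>0$ such that $u/h$ and $h/u$ are bounded in $\Gamma(y)$.
\end{quote}
\end{corollary}

We call $y$ \emph{singular} in the first case and \emph{regular} in the second, and denote the two sets by $\Sing(u)$ and $\Reg(u)$. The \emph{boundary trace} of $u$ consists of $\Sing(u)$ and, for each $y\in\Reg(u)$, the class of $\log(1+u)$ modulo functions with nontangential limit $0$ at $y$. Where $u$ has a finite nontangential limit, this class records that limit and nothing else.

\begin{theorem}\label{unique}
Let $u,v$ be positive solutions of \eqref{eq}. Then $u\le v$ in $\Omega$ if and only if
\begin{equation}\label{nt}
\limsup_{x\to y}\frac{1+u(x)}{1+v(x)}\le1\quad\text{nontangentially, for every }y\in\Reg(v).
\end{equation}
In particular, a positive solution is determined by its boundary trace.
\end{theorem}

Let $K\subset\bd$ be compact. We say that a function \emph{vanishes off $K$} if it tends to $0$ at every point of $\bd\setminus K$. There is a maximal solution $U_K$ vanishing off $K$, and $K$ is \emph{removable} if $U_K=0$. Put
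\[
\Capa(K)=\sup\{h(x_0):\ h\ge0\text{ is $F$-harmonic, vanishes off $K$, and }W_h^*\le1\}.
\]
We also need a local version. Take coordinates centred at $y\in\bd$ in which $\Omega$ is locally the epigraph of a function with Lipschitz constant at most $L/4$, where $L\ge1$. For $0<r\le r_0$, with $r_0$ small, put
\[
\Omega_r=\Omega\cap\{|x'|<r,\ |x_N|<Lr\},\qquad y_r=(0,Lr/2),\qquad K_r=K\cap\bar B_{r/2}(y).
\]
Let $\Capa_r(K,y)$ be the capacity of $K_r/r$ relative to the domain $\Omega_r/r$, the point $y_r/r$ and the operator $F(rx,X)$.

\begin{theorem}\label{cap}
\textup{(i)} $U_K(x_0)\approx\Capa(K)$. Thus $K$ is removable if and only if $\Capa(K)=0$.

\textup{(ii)} A point $y\in\bd$ belongs to $\Sing(U_K)$ if and only if
\begin{equation}\label{wiener}
\sum_{j\ge0}\Capa_{2^{-j}r_0}(K,y)^{q-1}=\infty .
\end{equation}

\textup{(iii)} Equation \eqref{eq} has a solution $u$ vanishing off $K$ with $\Sing(u)=K$ if and only if \eqref{wiener} holds at every $y\in K$. This solution is unique.
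\end{theorem}

If $F=\Delta$, $\Omega$ is of class $C^2$ and $h$ is the Poisson integral of a measure, then $W_h$ is comparable on $\bd$ to the Wolff potential of that measure, and $\Capa$ is comparable to the Bessel capacity $C_{2/q,q'}$ (see \cite{AH}). In that case Theorem~\ref{main} gives a new proof of the theorem of Mselati, Dynkin and Marcus, and Theorem~\ref{cap} corresponds to results of \cite{MV2}. Unlike \cite{MV3}, we do not describe all the traces that occur, and the trace is not expressed by a measure. Degenerate operators such as the $p$-Laplacian are not covered.

Several ideas come from linear potential theory. The set $\Sing(u)$ is modelled on the singular set of \cite{DK}, and cone integrals like $W_u$ occur in Ancona's appendix to \cite{VY}. Our approximating solutions imitate equilibrium potentials, and the operator $\Q$ below imitates Doob's transform. Strong barriers are used as in \cite{An}, and Baire's theorem as in boundary uniqueness theorems such as \cite{Da}. The main new ingredient is a family of barriers that depend nonlinearly on the solution itself and take the place of Green's function.

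\section{Proofs of the results}

\noindent\emph{Preliminaries.}
Pushing $\Omega$ inward along a smooth vector field transversal to $\bd$, we obtain domains $D_\beta$, $0<\beta<\beta_0$, with a common Lipschitz character, such that
\begin{equation}\label{Dbeta}
\{\rho>\beta\}\subset D_\beta\subset\{\rho>c\beta\}.
\end{equation}
Below, $D$ is either $\Omega$ or one of the $D_\beta$, and $\delta=\dist(\cdot,\partial D)$. We define $\Gamma^D$ and $W^D$ as before, with $D,\delta$ in place of $\Omega,\rho$. All constants are independent of $\beta$.

Put $\ell_0=\operatorname{diam}\Omega$ and $\LL=\{2^{-j}\ell_0:j\ge0\}$. There is $c_0\in(0,1/2)$ such that, for $x\in\bar D$ and $0<\ell\le\ell_0$, the ball $B_\ell(x)$ contains a point where $\delta\ge2c_0\ell$. Let $B(x,\ell)$ be the ball of radius $c_0\ell$ about such a point. We take $A\ge2/c_0$, so that $B(x,\ell)\subset\Gamma^D(x)$, and use one such $A$ for all the domains considered.

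We use three standard facts.

\smallskip\noindent(A) \emph{Comparison} \cite{IL,CIL,CKLS}. Let $G\subset\Omega$ be open and $k\ge0$. If $w_1$ is a subsolution and $w_2$ a supersolution of $F(x,D^2w)=kw^q$ in $G$, and $\limsup(w_1-w_2)\le0$ at $\partial G$, then $w_1\le w_2$. If $G\Subset\Omega$ is Lipschitz, the Dirichlet problem is solvable for non-negative continuous data. This is the only place where (F3) is used.

\smallskip\noindent(B) \emph{The Keller--Osserman estimate.} For a suitable $C$, the function
\[
J_{\xi,r}(x)=Cr^{2/(q-1)}(r^2-|x-\xi|^2)^{-2/(q-1)}
\]
satisfies $\Mp(D^2J_{\xi,r})\le J_{\xi,r}^q$ in $B_r(\xi)$. Hence $v^{q-1}\le C\delta^{-2}$ for every subsolution $v$ of \eqref{eq} in $D$.

\smallskip\noindent(C) \emph{Harnack's inequality} \cite{CC,QS}. If $v\ge0$ solves \eqref{eq} or is $F$-harmonic in $D$, then $\Mp(D^2v)\ge0$ and $\Mm(D^2v)\le C\delta^{-2}v$. The Krylov--Safonov inequality, applied along a chain of balls, gives a constant $b>0$ such that
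\begin{equation}\label{harnack}
v(x)\le C\Big(1+\frac{|x-x'|}{\min\{\delta(x),\delta(x')\}}\Big)^{b}v(x'),\qquad x,x'\in D.
\end{equation}
Locally bounded families of such functions are precompact for locally uniform convergence, and the limits solve the same equation. We denote by $\PP(D)$ the set of those that are positive.

\smallskip
Fix a smooth function $\eta$ with $\mathbf 1_{B_2}\le\eta\le\mathbf 1_{B_3}$. For $v\in\PP(D)$, $x\in\bar D$ and $0<\ell\le\ell_0$ put
\[
v_\ell(x)=\ell^{-N}\int_{D\cap\{\delta>c_0\ell\}}v(\xi)\,\eta\Big(\frac{x-\xi}{\ell}\Big)d\xi,\qquad e^v_\ell=\ell^2v_\ell^{q-1}.
\]
By \eqref{harnack}, $v_\ell(x)\approx v(\xi)$ whenever $|\xi-x|\le C\ell$ and $\delta(\xi)\ge c\ell$. In particular $v_\ell\approx v_{\ell/2}$. Moreover
\begin{equation}\label{slow}
\ell|Dv_\ell|+\ell^2\|D^2v_\ell\|\le Cv_\ell,
\end{equation}
and the same holds for $e_\ell^v$. The function $v_{\ell_0}$ is constant on $\bar D$.

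\begin{lemma}\label{dist}
There are $\theta\in(0,1)$, independent of $\beta$, and $d\in C^2(D)$ such that
\[
c\delta\le d\le\delta,\qquad |Dd|+d\|D^2d\|\le C,\qquad \Mp(D^2d^\theta)\le-c\,d^{\theta-2}.
\]
\end{lemma}

\begin{proof}
There is $L_0\ge1$ such that, for $x\in D$ and $r\ge\delta(x)$, some ball $B_r(\xi)$ with $|x-\xi|\le L_0r$ is disjoint from $D$. Let $P(\tau)=2-\tau^{-n}$ with $n>\Lambda(N-1)/\lambda$, so that $\Mp(D^2[P(|x|)])=-c|x|^{-n-2}$. Choose $\theta\in(0,1)$ with $(2L_0)^\theta P(L_0)<P(2L_0)$, and put
\[
\bar\psi(x)=\min\{r^\theta P(|x-\xi|/r):\ B_r(\xi)\cap D=\emptyset,\ |x-\xi|\le2L_0r\}.
\]
Since $1\le P\le2$ on $[1,\infty)$, we have $\bar\psi\approx\delta^\theta$, and the minimum is attained with $r\approx\delta(x)$. A minimizer has $|x-\xi|<2L_0r$, since otherwise a ball of radius $2L_0r$ would give a smaller value. It therefore remains admissible near $x$. It follows that $\bar\psi$ is continuous and $\Mp(D^2\bar\psi)\le-c\delta^{\theta-2}$ in the viscosity sense.

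Perron's method now gives a solution of $\Mp(D^2\psi)=-\delta^{\theta-2}$ with $0\le\psi\le C\bar\psi$. Comparison with a paraboloid in $B_{\delta(x)/2}(x)$ gives $\psi\ge c\delta^\theta$. By the Evans--Krylov and Schauder estimates \cite{CC}, $\psi\in C^2$ and $\delta|D\psi|+\delta^2\|D^2\psi\|\le C\delta^\theta$. Take $d=c\psi^{1/\theta}$.
\end{proof}

We set $d=0$ on $\partial D$.

\begin{lemma}\label{W}
\textup{(a)} For $v\in\PP(D)$ and $x\in\bar D$,
\[
W^D_v(x)\approx\sum_{\ell\in\LL,\ \ell\ge d(x)}e^v_\ell(x)\approx\sum_{\ell\in\LL,\ \ell\ge d(x)/2}e^v_\ell(x).
\]

\textup{(b)} If $v\in\PP(D)$, $x,x'\in\bar D$ and $|x-x'|+\delta(x')\le\alpha r$, then
\[
\int_{\Gamma^D(x)\cap\{\delta\ge r\}}v^{q-1}\delta^{2-N}d\xi\le C(\alpha)\,W^D_v(x').
\]
In particular $W_v^D(x)\le CW_v^D(y)$ for $y\in\partial D$ and $x\in\Gamma^D(y)$, and $\sup_{\bar D}W^D_v\le C\sup_{\partial D}W^D_v$.

\textup{(c)} If $w$ solves \eqref{eq} in $\Omega$, then $W^{D_\beta}_w\le C(1+W_w)$ on $\bar D_\beta$.

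\textup{(d)} The map $x\mapsto\mathbf 1_{\Gamma^D(x)}\delta^{2-N}$ is continuous from $\bar D$ to $L^1(D)$.
\end{lemma}

\begin{proof}
(a) The set $\Gamma^D(x)\cap\{\ell/2<\delta\le\ell\}$ has measure at most $C\ell^N$, is empty unless $\ell\ge\delta(x)/(A+1)$, and $v\approx v_\ell(x)$ on it. This gives the upper bound for $W_v^D$, because consecutive terms $e_\ell^v$ are comparable. For the lower bound, integrate over the balls $B(x,\ell)$ with $\ell\ge d(x)/2$. On these balls $\delta\approx\ell$, so they have bounded overlap.

(b) In the same way the integral is at most $C\sum_{\ell\ge r}e^v_\ell(x)$, and $e_\ell^v(x)\le C(\alpha)e_\ell^v(x')$ for $\ell\ge r$. Now apply (a) at $x'$. For the last assertions take $r=\delta(x)/(A+1)$ and $x'=y$.

(c) The measure estimate in (a) gives
\begin{equation}\label{tail}
\int_{\Gamma^D(x)\cap\{\delta<r\}}\delta^{2-N}d\xi\le Cr^2 .
\end{equation}
We have $\Gamma^{D_\beta}(x)\subset\Gamma(x)$. Where $\delta\ge\beta$ we have $\delta\le\rho\le2\delta$. On the rest of $D_\beta$ use \eqref{tail} and $w^{q-1}\le C\beta^{-2}$, which follows from \eqref{Dbeta} and (B).

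(d) The Lipschitz function $\xi\mapsto A\delta(\xi)-|\xi-x|$ has non-zero gradient a.e., so its zero set has measure zero. The claim follows from dominated convergence and \eqref{tail}.
\end{proof}

\step{Barriers depending on the solution.}
Let $\Theta(s,x)$ be a $C^2$ function of $s>0$ and $x$. Given $(s,x)$ and $p\in\R^N$, put $U(x')=s+p\cdot(x'-x)$ and define
\[
\nabla\Theta=D\big[\Theta(U,\cdot)\big](x),\qquad \Q\Theta=s^{-1}D^2\big[U\,\Theta(U,\cdot)\big](x).
\]
The operator $\Q$ is linear. Writing $\odot$ for the symmetrized tensor product, we have
\begin{gather*}
\Q(\Theta_1\Theta_2)=\Theta_1\Q\Theta_2+\Theta_2\Q\Theta_1+2\nabla\Theta_1\odot\nabla\Theta_2,\qquad
\Q\Phi(\Theta)=\Phi'(\Theta)\Q\Theta+\Phi''(\Theta)\nabla\Theta\otimes\nabla\Theta,\\
\Q(e/s)=s^{-1}D^2e,\qquad \Q e=D^2e+2s^{-1}p\odot De\qquad\text{if }e=e(x).
\end{gather*}
We say that $\Theta$ is \emph{attached to} a positive continuous function $v$ if it is defined and $C^2$ near the graph of $v$. \emph{All statements about such a $\Theta$ are then meant for $s=v(x)$ and for every $p$}, and we also write $\Theta$ for the function $x\mapsto\Theta(v(x),x)$.

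\begin{lemma}\label{transfer}
Let $F(x,D^2v)=f$, let $\Theta$ be attached to $v$ with $\Theta+s\Theta_s>0$, and let $f,g$ be continuous. Then, in the viscosity sense,
\begin{align*}
\Mp(\Q\Theta)\le g\ &\Longrightarrow\ F(x,D^2(v\Theta))\le(\Theta+s\Theta_s)f+vg,\\
\Mm(\Q\Theta)\ge g\ &\Longrightarrow\ F(x,D^2(v\Theta))\ge(\Theta+s\Theta_s)f+vg.
\end{align*}
\end{lemma}

\begin{proof}
Let $\phi\in C^2$ touch $v\Theta$ from below at $x$. By the implicit function theorem, $\phi=\tilde\phi\,\Theta(\tilde\phi,\cdot)$ near $x$, where $\tilde\phi\in C^2$ touches $v$ from below. At $x$, with $p=D\tilde\phi(x)$,
\[
D^2\phi=(\Theta+s\Theta_s)D^2\tilde\phi+v\,\Q\Theta .
\]
The first implication follows from (F1) and (F2). The second is proved in the same way.
\end{proof}

Let $v\in\PP(D)$ and $0<\ell\le\ell_0$. Put $t=d/\ell$ and $\gamma=1/(2b+2)$, and attach to $v$ the functions
\[
R=\frac{v_\ell(x)\,t^\theta}{s},\qquad S=S_\ell=R^\gamma .
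\]
Clearly $S_s<0$. By \eqref{harnack},
\begin{equation}\label{Ssize}
c\,t^{1/2}\le S\le C\,t^{-1/2}\qquad\text{where }t\le2 .
\end{equation}
Put $P=v_\ell t^\theta$, $\pi=\nabla R/R=DP/P-p/s$ and $Y=d^{-2}+|\pi|^2$. Then $\nabla S=\gamma S\pi$ and
\[
\Q S=\gamma S\big(D^2P/P-(1-\gamma)\pi\otimes\pi\big).
\]
Where $t\le2$, Lemma~\ref{dist} and \eqref{slow} give $|DP|\le CP/d$ and $\Mp(D^2P)\le(-c+Ct)Pd^{-2}$. Consequently
\begin{equation}\label{QS}
|p/s|\le|\pi|+C/d,\qquad \Mp(\Q S)\le S\,(-cY+Ctd^{-2})\qquad\text{where }t\le2 .
\end{equation}
If $\ell=\ell_0$, the term $Ctd^{-2}$ is absent, because $v_{\ell_0}$ is constant.

\begin{lemma}\label{block}
For every $m\ge1$ there is $t_m\in(0,1/2)$ with the following property. Let $e=e(x)>0$ be $C^2$, and let $\Phi\in C^2(0,\infty)$ be concave and non-decreasing. At every point where
\begin{equation}\label{blockhyp}
t\le t_m,\qquad \ell|De|+\ell^2\|D^2e\|\le me,\qquad |\Phi(S)|\le m\,t^{-1/2}S\Phi'(S),
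\end{equation}
we have
\begin{equation}\label{gain}
\Mp\big(\Q(e\,\Phi(S))\big)\le-c\,e\,S\Phi'(S)\,d^{-2}.
\end{equation}
If $\ell=\ell_0$ and $e$ is constant, \eqref{gain} holds throughout $D$.
\end{lemma}

\begin{proof}
By \eqref{QS} and \eqref{blockhyp}, $\|\Q e\|\le Cme\,tY$ and $|De|\,|\nabla S|\le Cme\,tSY$. The product and chain rules, with $\Phi''\le0$, give
\[
\Mp\big(\Q(e\,\Phi(S))\big)\le e\,S\Phi'(S)\,Y\big(-c+Ct+Cm^2t^{1/2}+Cmt\big).
\]
Take $t_m$ small. In the last case of the statement the three error terms are absent.
\end{proof}

We shall use the three concave functions
\[
\Phi_1(S)=2-\frac1{1+S},\qquad \Phi_2(S)=-\Big(1-\frac S\sigma\Big)_+^3,\qquad \Phi_3(S)=1+\frac S\sigma,
\]
where $0<\sigma\le1$. By \eqref{Ssize}, they satisfy the last condition in \eqref{blockhyp} for $t\le1$, with $m$ independent of $\sigma$. The weight $e$ will be either $e_\ell^w$ with $w\in\PP(D)$, or
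\[
e_{\xi,\ell}(x)=\tfrac14+|x-\xi|^2/\ell^2 .
\]
Fix one $m$ that is valid for all these choices, and put $t_*=t_m$. Then use \eqref{Ssize} to fix $\sigma$ so small that
\begin{equation}\label{sigma}
S\ge4\sigma\qquad\text{where }t_*\le t\le2 .
\end{equation}

The first barrier replaces the Green potential of $v^q$.

\begin{lemma}\label{B}
Let $v\in\PP(D)$ and $M=\sup_DW_v^D<\infty$. There is a function $\B$ attached to $v$ such that
\[
|\B|\le C_1M,\qquad -C_1M\le s\B_s\le0,\qquad \Mp(\Q\B)\le-c_1v^{q-1}.
\]
\end{lemma}

\begin{proof}
Put
\[
\B=e^v_{\ell_0}\Phi_1(S_{\ell_0})+\sum_{\ell\in\LL,\ \ell\ge d}e_\ell^v\,\Phi_2(S_\ell).
\]
By \eqref{sigma}, the term of index $\ell$ in the sum vanishes near the part of the graph where $t_*\le t\le2$. So $\B$ is $C^2$ near the graph. Since $|\Phi_i|$ and $S\Phi_i'$ are bounded for $i=1,2$, the first two assertions follow from Lemma~\ref{W}(a). Every term satisfies \eqref{gain}, and $\Mp$ is subadditive. It therefore suffices to find, at each $x\in D$, one term that contributes $-cv^{q-1}$.

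Suppose first that $S_{\ell_0}>\sigma/2$ at $x$. Then $v(x)\le Cv_{\ell_0}$. As $S\Phi_1'(S)\ge ct^{1/2}$, the first term contributes at most $-c\,v_{\ell_0}^{q-1}t^{-3/2}\le-cv(x)^{q-1}$.

Otherwise let $\ell\in\LL$ be the smallest scale with $\ell\ge d(x)$ and $S_\ell\le\sigma/2$. By \eqref{sigma}, $t<t_*<1/2$, so $S_{\ell/2}>\sigma/2$ by minimality. Since $v_\ell\approx v_{\ell/2}$, it follows that $S_\ell\ge c$. Hence $S_\ell\Phi_2'(S_\ell)\ge c$ and $v_\ell(x)\ge cv(x)$. The term of index $\ell$ contributes at most $-c\,\ell^2v_\ell^{q-1}d^{-2}\le-cv(x)^{q-1}$.
\end{proof}

\step{Proof of Theorem~\ref{tame}.}
(i) We may assume $v>0$. Let $D=D_\beta$. By Lemma~\ref{W}(b,c), $W_v^D\le M':=C(1+M)$. For $0<\tau\le1$ let $v^\tau$ be the solution of \eqref{eq} in $D$ with boundary values $\tau v$, and put $M_\tau=\sup_DW^D_{v^\tau}$. Since $v^\tau\le v$, we have $M_\tau\le M'$. Set
\[
k=\frac{q-1}{c_1},\qquad \kappa=\min\Big\{\frac12,\frac1{4kC_1M'}\Big\},\qquad C_2=2kC_1 .
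\]
With $\B$ attached to $v^\tau$ by Lemma~\ref{B}, put
\[
\Theta=1-\kappa\exp\big(-k(\B+C_1M_\tau)\big).
\]
Then $1-\kappa\le\Theta\le1-\kappa e^{-C_2M_\tau}$ and $-1/4\le s\Theta_s\le0$. Since $\Theta$ is an increasing concave function of $\B$,
\[
\Mp(\Q\Theta)\le-(q-1)(1-\Theta)(v^\tau)^{q-1}.
\]
By Lemma~\ref{transfer} and the inequality $\Theta-(q-1)(1-\Theta)\le\Theta^q$, the function $v^\tau\Theta$ is a supersolution of \eqref{eq}. Therefore
\begin{equation}\label{iter}
v^{(1-\kappa)\tau}\le\big(1-\kappa e^{-C_2M_\tau}\big)v^\tau .
\end{equation}

Let $\tau_j=(1-\kappa)^j$. By \eqref{iter}, $M_{\tau_{j+1}}\le(1-\kappa e^{-C_2M'})^{q-1}M_{\tau_j}$, so $\sum_jM_{\tau_j}\le C(M)$. Again by \eqref{iter},
\[
v^{\tau_{j+1}}/\tau_{j+1}\le(1+C_2M_{\tau_j})\,v^{\tau_j}/\tau_j ,
\]
and hence $v^{\tau_j}/\tau_j\le C(M)v$ for all $j$.

Let $h_\beta$ be the $F$-harmonic function in $D$ with boundary values $v$. The function $\tilde v=v^\tau/\tau$ has the same boundary values and solves $F(x,D^2\tilde v)=\tau^{q-1}\tilde v^q$. Comparison gives
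\[
\tilde v\le h_\beta\le\tilde v+C\tau^{q-1}(\max\nolimits_{\bar D}v)^q\,(\ell_0^2-|x-x_0|^2).
\]
Letting $\tau=\tau_j\to0$, we obtain $v\le h_\beta\le C(M)v$. Now let $\beta\to0$ along a subsequence.

(ii) Attach $\B$ to $h$ in $D=\Omega$, and let $M'=\sup_\Omega W_h\le CM$. Put $\Theta=\kappa(2-\B/(C_1M'))$, where $0<\kappa\le1/3$. Then $\kappa\le\Theta\le3\kappa$, $\Theta_s\ge0$, and by Lemma~\ref{transfer}
\[
F(x,D^2(h\Theta))\ge\frac{\kappa c_1}{C_1M'}\,h^q\ge(h\Theta)^q
\]
if $\kappa=c(1+M)^{-1/(q-1)}$ with $c$ small. The solution of \eqref{eq} in $D_\beta$ with boundary values $h$ thus lies between $\kappa h$ and $h$. Let $\beta\to0$ along a subsequence.\qed

\step{A minimum principle.}
The second barrier involves two solutions. Its weights come from $v$, but it is attached to $u$.

\begin{lemma}\label{A}
Let $u,v$ be positive solutions of \eqref{eq} in $D$. There is a function $\A$ attached to $u$ such that
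\[
\A\approx W^D_v,\qquad \A_s\le0,\qquad \Mp(\Q\A)\le Cv^{q-1}.
\]
\end{lemma}

\begin{proof}
Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $|\zeta'|\le C\sqrt\zeta$. Let $S_\ell$ be the functions attached to $u$, and put
\[
\A=\sum_{\ell\in\LL}e^v_\ell\,\zeta(d/\ell)\,\Phi_1(S_\ell).
\]
The sum is locally finite. The first assertion follows from Lemma~\ref{W}(a), and the second is clear. By Lemma~\ref{block}, the terms with $t\le t_*$ contribute a non-positive amount to $\Mp(\Q\A)$.

At each point there remain boundedly many terms, those with $t_*<t\le2$. For these, $S_\ell\approx1$ and $\Phi_1'(S_\ell)\approx1$. The weight $e=e_\ell^v\zeta(t)$ satisfies $|De|\le Ce^v_\ell\sqrt\zeta/d$ and $\|D^2e\|\le Ce_\ell^v/d^2$. By \eqref{QS} and the product rule, such a term contributes at most
\[
e_\ell^v\big(Cd^{-2}+C\sqrt\zeta\,|\pi|/d-c\,\zeta|\pi|^2\big)\le Ce_\ell^vd^{-2}\le Cv^{q-1}.
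\]
The last step uses $\ell\approx d$ and \eqref{harnack}.
\end{proof}

From now on $a=\min\{1,q-1\}$ and $z=v/u$.

\begin{lemma}\label{min}
There is a constant $C_3$ with the following property. Let $u,v,\A$ be as in Lemma~\ref{A} and let $\kappa>0$. Let $\Theta$ be attached to $u$ near $x^*\in D$, with $\Theta_s\le0$ and $\Mp(\Q\Theta)\le0$. If $z^a+\kappa\A+\Theta$ has a local minimum at $x^*$, then $z(x^*)^a\ge1-C_3\kappa$.
\end{lemma}

\begin{proof}
We may assume $z(x^*)<1$. Let $\mu$ be the value of the minimum, and put $Z=\mu-\kappa\A-\Theta$. Near $x^*$ we have $0<Z\le z^a$, with $Z=z^a$ at $x^*$. So $w=uZ^{1/a}$ touches $v$ from below at $x^*$. Since $Z_s\ge0$ and $Z^{1/a}$ is a convex increasing function of $Z$, Lemmas~\ref{transfer} and~\ref{A} give, near $x^*$,
\[
F(x,D^2w)\ge g:=Z^{1/a}u^q-C_3\kappa\,Z^{1/a-1}u\,v^{q-1}.
\]
At $x^*$, because $z<1$ and $a\le q-1$,
\[
g-v^q=zu^q\big(1-C_3\kappa z^{q-1-a}-z^{q-1}\big)\ge zu^q(1-C_3\kappa-z^a).
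\]
Suppose that the right side is positive. Then, for small $\varepsilon$ and $r$, the function $w+\varepsilon(r^2-|x-x^*|^2)$ is a subsolution of \eqref{eq} in $B_r(x^*)$. It is at most $v$ on the sphere and exceeds $v$ at $x^*$. This contradicts (A).
\end{proof}

\step{Proof of Theorem~\ref{main}.}
We lower the boundary values of $u$ only at points where the cone integral of the \emph{resulting} solution is large. This leads to a fixed point problem.

\begin{proposition}\label{approx}
Let $u$ be a positive solution in $\Omega$, let $w\le u$ be a tame solution, possibly zero, and let $M\ge1$. There is a solution $v$ such that
\[
w\le v\le u,\qquad W_v^*\le C(M+W_w^*),\qquad v\ge\Big(1-\frac{C(1+W_u)}M\Big)u .
\]
\end{proposition}

\begin{proof}
Let $D=D_\beta$, and let $\zeta$ be as in the proof of Lemma~\ref{A}.

\emph{Step 1: the fixed point.} For $f\in C(\partial D)$ with $w\le f\le u$, let $v_f$ be the solution in $D$ with boundary values $f$. Define
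\[
Tf=w+(u-w)\,\zeta\big(W^D_{v_f}/M\big)\quad\text{on }\partial D .
\]
By (A), $\|v_f-v_{f'}\|_\infty\le\|f-f'\|_\infty$, so $T$ is continuous. By Lemma~\ref{W}(d) its range is equicontinuous. Schauder's theorem gives a fixed point $f$. The solution $v=v_f$ is continuous on $\bar D$, satisfies $w\le v\le u$, and on $\partial D$
\begin{equation}\label{compl}
v=u\ \text{ where }W^D_v\le M,\qquad v=w\ \text{ where }W_v^D\ge2M .
\end{equation}
The first condition excludes $v\equiv0$, so $v>0$ in $D$. By Lemma~\ref{W}(d), $W^D_v$ is continuous on $\bar D$.

\emph{Step 2: $W^D_v\le C(M+W_w^*)$ on $\partial D$.} By Lemma~\ref{W}(b,c), $W^D_w\le C(1+W^*_w)$. Let $\Sigma=\{y\in\partial D:W_v^D(y)\le2M\}$, a closed set. If $\Sigma$ is empty, then $v=w$ and we are done. Otherwise let $y\in\partial D\setminus\Sigma$, let $y'$ be a nearest point of $\Sigma$, and put $r=|y-y'|$.

By \eqref{compl}, $v=w$ on $\partial D\cap B_r(y)$. By (F1), $w+J_{y,r}$ is a supersolution in $D\cap B_r(y)$. Hence $v\le w+Cr^{-2/(q-1)}$ in $D\cap B_{r/2}(y)$, and \eqref{tail} gives
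\[
\int_{\Gamma^D(y)\cap B_{r/2}(y)}v^{q-1}\delta^{2-N}d\xi\le CW^D_w(y)+C .
\]
On the rest of $\Gamma^D(y)$ we have $\delta\ge r/(2A)$. By Lemma~\ref{W}(b), the integral over that part is at most $CW_v^D(y')\le CM$.

\emph{Step 3: the lower bound.} Let $\A$ be given by Lemma~\ref{A}, and choose $\kappa=C/M$ so that $\kappa\A\ge W_v^D/M$. Put $\Psi=z^a+\kappa\A$. At a point $y\in\partial D$, either $W^D_v(y)>M$, or $v(y)=u(y)>0$ by \eqref{compl}. In both cases $\liminf_{x\to y}\Psi\ge1$.

If $\inf_D\Psi<1-C_3\kappa$, the infimum is therefore attained at an interior point, where $z^a<1-C_3\kappa$. Lemma~\ref{min} excludes this. Thus $z^a\ge1-C_3\kappa-\kappa\A$ in $D$. By Lemma~\ref{W}(c), $\A\le CW^D_u\le C(1+W_u)$, and Bernoulli's inequality gives $z\ge1-C(1+W_u)/M$.

\emph{Step 4: the limit.} Along a sequence $\beta\to0$ these solutions converge locally uniformly to a solution $v$ in $\Omega$, and the pointwise bounds pass to the limit. Given $y\in\bd$, choose $y_\beta\in\partial D_\beta$ tending to $y$. Every point of $\Gamma(y)$ eventually lies in $\Gamma^{D_\beta}(y_\beta)$. So Step~2 and Fatou's lemma give $W_v(y)\le C(M+W_w^*)$.
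\end{proof}

Put $v_0=0$, and obtain $v_k$ from the proposition with $w=v_{k-1}$ and $M=k$. The sequence is increasing, tame, and satisfies the stated estimate. By Theorem~\ref{tame}(i), each $v_k$ is moderate.\qed

\step{Proof of Corollary~\ref{dich}.}
If $u/h$ is bounded in $\Gamma(y)$ for some tame $h$, then $W_u(y)<\infty$. Conversely, let $W_u(y)<\infty$. By Lemma~\ref{W}(b), $W_u$ is bounded in $\Gamma(y)$, so $u/2\le v_k\le u$ there for large $k$. Take the function $h$ that Theorem~\ref{tame}(i) associates with $v_k$.\qed

\step{Proof of Theorem~\ref{unique}.}
The necessity of \eqref{nt} is clear. Assume \eqref{nt}, and take $D=\Omega$, $0<\kappa<1/C_3$ and $\A$ as in Lemma~\ref{A}. Put
\[
\Psi=z^a+\kappa\A+\kappa/u,\qquad \omega=(1-C_3\kappa-\Psi)_+,\qquad G=\{\omega>0\}.
\]
It suffices to prove $\omega\equiv0$, since letting $\kappa\to0$ then gives $z\ge1$. The function $\kappa/s$ is decreasing in $s$ and $\Q(\kappa/s)=0$. So Lemma~\ref{min} gives:
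\begin{itemize}
\item[$(*)$] if $\Theta$ is attached to $u$, $\Theta_s\le0$ and $\Mp(\Q\Theta)\le0$ near a point of $G$, then $\omega-\Theta$ has no local maximum at that point.
\end{itemize}

\emph{Step 1: $G$ approaches $\bd$ only tangentially.} In $G$ we have $z^a<1-C_3\kappa$, $u>\kappa$ and $W_v\le C/\kappa$. In particular
\[
\frac{1+u}{1+v}-1\ge(1-z)\frac u{1+u}
\]
is bounded below on $G$ by a positive constant. Fix $\alpha=6/t_*$, and suppose that points $x_j\in G\cap\Gamma_\alpha(y)$ converge to $y\in\bd$. Lemma~\ref{W}(b), with $x=y$, $x'=x_j$ and $r=\rho(x_j)$, shows that $W_v(y)<\infty$. This contradicts \eqref{nt}. Hence $\bd$ is the union of the closed sets
\[
E_j=\{y\in\bd:\ G\cap\Gamma_\alpha(y)\cap B_{1/j}(y)=\emptyset\},\qquad j\ge1 .
\]

\emph{Step 2: $\omega$ tends to $0$ at $\bd$.} Suppose that $E_0=\{y\in\bd:\limsup_{x\to y}\omega>0\}$ is not empty, and let $E$ be its closure. By Baire's theorem there are $j\geq1$, $y_0\in E_0$ and $0<r_1<\min\{1/j,\ell_0\}$ with $E\cap B_{r_1}(y_0)\subset E_j$. Put $\mu(r)=\sup_{\Omega\cap B_r(y_0)}\omega\le1$. We claim that
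\begin{equation}\label{decay}
\mu(r)\le\tfrac12\mu(2r),\qquad 0<r\le r_1/2 .
\end{equation}

Let $\xi\in G\cap B_r(y_0)$, let $y'$ be a nearest point of $E$, and put $\ell=|\xi-y'|/2<r/2$. Then $y'\in E_j$ and $\bar B_\ell(\xi)\subset B_{2r}(y_0)\setminus E$. Every $x\in G\cap\bar B_\ell(\xi)$ satisfies $|x-y'|\le3\ell<1/j$. It therefore lies outside $\Gamma_\alpha(y')$, and $d(x)\le\rho(x)\le3\ell/\alpha<t_*\ell$. By Lemma~\ref{block}, the function
\[
\Theta=\mu(2r)\,e_{\xi,\ell}\,\Phi_1(S_\ell),
\]
attached to $u$, satisfies the hypotheses of $(*)$ in $G\cap B_\ell(\xi)$.

Now $\omega\le\Theta$ on $\Omega\cap\partial B_\ell(\xi)$, and $\omega$ tends to $0$ at $\bd\cap\bar B_\ell(\xi)$. A positive supremum of $\omega-\Theta$ over $\Omega\cap B_\ell(\xi)$ would thus be attained in $G\cap B_\ell(\xi)$, contrary to $(*)$. So $\omega(\xi)\le\Theta(\xi)\le\mu(2r)/2$, which proves \eqref{decay}. But \eqref{decay} implies $\mu(r)\to0$, whereas $y_0\in E_0$. Hence $E_0$ is empty.

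Finally, if $\omega\not\equiv0$, Step~2 shows that $\omega$ attains its maximum in $G$. This contradicts $(*)$ with $\Theta=0$.\qed

\step{Proof of Theorem~\ref{cap}.}
We first recall the construction of $U_K$. Consider all subsolutions $w$ in $\Omega$ that vanish off $K$. If $y\in\bd$ and $\bar B_r(y)\cap K=\emptyset$, then $w\le J_{y,r}$ in $\Omega\cap B_r(y)$. Lemma~\ref{dist} and comparison then give $w\le C(r)(|x-y|^2+Cd^\theta)$ in $\Omega\cap B_{r/2}(y)$. By Perron's method, the supremum $U_K$ of these subsolutions is a solution, and it vanishes off $K$.

(i) If $h$ is admissible in the definition of $\Capa(K)$, Theorem~\ref{tame}(ii) gives $ch\le U_K$. Conversely, let $u=U_K>0$. By (B), $W_u(x_0)\le C$. Proposition~\ref{approx}, with $w=0$ and $M$ a large constant, gives a solution $v\le u$ with $v(x_0)\ge u(x_0)/2$ and $W_v^*\le C$. Theorem~\ref{tame}(i) gives an $F$-harmonic $h$ with $v\le h\le Cv$. Then $ch$ is admissible for $c$ small, so $u(x_0)\le C\Capa(K)$.

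(ii) Let $u=U_K$, and let $V_r$ be the maximal solution in $\Omega_r$ vanishing off $K_r$. Extended by zero, $V_r$ is a subsolution in $\Omega$, so $V_r\le u$. We may therefore assume $u>0$. The domains $\Omega_r/r$ are uniformly Lipschitz, so (i) and scaling give
\[
r^2V_r(y_r)^{q-1}\approx\Capa_r(K,y)^{q-1}.
\]
Put $\varepsilon(r)=r^2u(y_r)^{q-1}$. By Lemma~\ref{W}(a), $y$ is singular if and only if $\sum_j\varepsilon(2^{-j}r_0)=\infty$. Thus \eqref{wiener} implies $y\in\Sing(u)$.

For the converse put $\ell=r/2$, and attach to $u$ the function
\[
\Theta=1-e_{y,\ell}\,\Phi_3(S_\ell)\qquad\text{in }\Omega\cap\bar B_\ell(y).
\]
It is negative on the sphere and, by \eqref{sigma}, wherever $t\ge t_*$. Where $\Theta>0$ we have $\Theta<1$, $\Theta_s\ge0$ and, by Lemma~\ref{block}, $\Mm(\Q\Theta)\ge0$. By Lemma~\ref{transfer}, the function $u\Theta_+$, extended by zero, is a subsolution in $\Omega_r$. It vanishes off $K_r$, so $u\Theta_+\le V_r$.

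Let $\tau$ be a small power of $1/2$ and $x=y_{\tau r}$, so that $|x-y|\le\ell/4$. If $S_\ell(x)\le\sigma$, then $\Theta(x)\ge3/8$, and $u(x)\le3V_r(x)\le C(\tau)V_r(y_r)$ by Harnack's inequality. If $S_\ell(x)>\sigma$, then $u(x)\le Cu_\ell(x)\le Cu(y_r)$, with $C$ independent of $\tau$. In both cases
\[
\varepsilon(\tau r)\le C(\tau)\Capa_r(K,y)^{q-1}+C\tau^2\varepsilon(r).
\]
Fix $\tau$ with $C\tau^2\le1/2$, and sum over $r=2^{-j}r_0$, $0\le j\le n$. If the series in \eqref{wiener} converges, the partial sums of $\sum_j\varepsilon(2^{-j}r_0)$ are bounded, and $y$ is regular.

(iii) A solution $u$ vanishing off $K$ satisfies $u\le U_K$, and $\Sing(u)\subset\Sing(U_K)\subset K$. So one with $\Sing(u)=K$ exists if and only if $\Sing(U_K)=K$, which by (ii) is the stated condition. Two such solutions have the same boundary trace, and they coincide by Theorem~\ref{unique}.\qed

\end{document}
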